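\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Distinct Hecke eigenvalues in prime level]{Distinct Hecke eigenvalues in prime level and spectra of Cayley graphs of $\PGL_2(\F_q)$}
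\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the distinct eigenvalues of a fixed Hecke operator $T_p$ on cusp forms of fixed weight, prime level $q$ and nebentypus $\chi$. This space has dimension of order $q$, but the trace formula produces only about $\log q$ distinct eigenvalues. We prove that there are at least $q^{1/2-\eps}$ of them for almost all primes $q$ and almost all $\chi$. This is a power saving for the average multiplicity of an eigenvalue.

We prove the same bound for the adjacency operator of a Cayley graph of $\PGL_2(\F_q)$ inside almost every irreducible representation. It holds for fixed generators, including those of Lubotzky, Phillips and Sarnak, at almost all primes, and for random generators at all primes. The proofs use Galois conjugation and reduction modulo $q$ to replace the level $q$ by a weight of size about $q^{1/2}$. In the weight aspect, multiplicities are controlled by an $\ell$-adic differential equation.
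\end{abstract}
\maketitle

\section{Introduction}

Let $q$ be a prime, let $w\geq 2$ be a fixed integer, and let $\chi$ be a Dirichlet character modulo $q$ with $\chi(-1)=(-1)^w$. The space $S_w(q,\chi)$ of cusp forms of weight $w$, level $q$ and nebentypus $\chi$ has dimension $(w-1)q/12+O_w(1)$. For a fixed prime $p\neq q$, the Hecke operator
\[
T_p\Big(\sum_{n} a_n e^{2\pi inz}\Big)=\sum_{n}\big(a_{pn}+\chi(p)p^{w-1}a_{n/p}\big)e^{2\pi inz}
\]
is diagonalizable on this space. We write $\nu(q,\chi)$ for the number of its distinct eigenvalues.

As the level or the weight grows, the normalized eigenvalues of $T_p$ equidistribute with respect to a measure without atoms \cite{Ser97,CDF97}. Murty and Sinha \cite{MS09} made this effective for the trivial character, and showed that every eigenvalue has multiplicity $O(q/\log q)$. Hence there are $\gg\log q$ distinct eigenvalues. Sarnak and Zubrilina \cite{SZ24} improved the constant, following \cite{Sar02}. The logarithm appears because the trace of $T_p^j$ is understood only while $p^j$ is at most a fixed power of $q$. B\'erard's bound \cite{Ber77} for the multiplicities of Laplace eigenvalues has the same limitation. One expects repeated eigenvalues to be rare, so that $\nu(q,\chi)$ should have order $q$.

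We consider two questions suggested by this gap:
\begin{enumerate}
\item Is $\nu(q,\chi)$ at least a positive power of $q$?
\item Does the adjacency operator of a Cayley graph of $\PGL_2(\F_q)$ have polynomially many distinct eigenvalues inside a single irreducible representation?
\end{enumerate}

We answer the first question for almost all primes and almost all characters. Throughout, $0<\eps\leq 1/3$ is fixed.

\begin{theorem}\label{thm:hecke}
Fix $p$ and $w\geq2$. All but $O(X^{1-\eps/2})$ primes $q\leq X$ have the following property. If $\chi$ is a character modulo $q$ of order $n$ with $\chi(-1)=(-1)^w$, then
\[
\nu(q,\chi)\geq q^{-\eps}\min\{n^{1/2},\,n^2/q\}.
\]
\end{theorem}

By the divisor bound, only $O(q^{1-\eps/2})$ characters have order less than $q^{1-\eps}$. For all the others the theorem gives
\[
\nu(q,\chi)\geq q^{1/2-2\eps},
\]
so the average multiplicity $\dim S_w(q,\chi)/\nu(q,\chi)$ is $O(q^{1/2+2\eps})$. We know of no earlier unconditional lower bound for $\nu(q,\chi)$ by a power of $q$.

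\begin{remark}
A nonzero eigenvalue $a$ of $T_p$ determines $\chi(p)=a/\bar a$. Let $t$ be the order of $p$ in $\F_q^\times/\{\pm1\}$. As $\chi$ runs over the even characters of order $(q-1)/2$, the value $\chi(p)$ runs over all primitive $t$-th roots of unity. So for the primes of Theorem \ref{thm:hecke}, the operator $T_p$ has $\gg q^{1/2-2\eps}\ord_q(p)$ distinct eigenvalues on $S_2(\Gamma_1(q))$.
\end{remark}

\begin{remark}
Theorem \ref{thm:hecke} falls short of the expected truth in three ways. The exponent should be $1$. The bound is empty for characters of order at most $q^{1/2}$, including the trivial character. Finally, it does not improve the bound for the largest multiplicity.
\end{remark}

\subsection{Generalization to Cayley graphs of \texorpdfstring{$\PGL_2(\F_q)$}{PGL2(Fq)}}

Let $q\geq5$. Apart from four representations of dimension $1$ or $q$, the irreducible complex representations of $\PGL_2(\F_q)$ are the representations $\rho_\psi$ of dimension $q\pm1$. Here $\psi$ is a character of order at least $3$ of a cyclic group of order $q\mp1$ (see \S\ref{ss:reps}). The adjacency operator of the Cayley graph with a symmetric set of generators $S$ splits into the Hermitian blocks $\sum_{s\in S}\rho(s)$. Such blocks were studied numerically by Lafferty and Rockmore \cite{LR92}, and their analogues for $\mathrm{SU}(2)$ by Gamburd, Jakobson and Sarnak \cite{GJS99}. Here too the method of moments stops at words of length $O(\log q)$.

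\begin{theorem}\label{thm:cayley}
Let $K$ be a number field, and let $S=S^{-1}$ be a finite subset of $\PGL_2(K)$ that generates an infinite group. All but $O(X^{1-\eps/2})$ primes $q\leq X$ have the following property. If $\fq$ is a prime of $K$ with residue field $\F_q$ and $\psi$ has order $n\geq3$, then
\[
\sum_{s\in S}\rho_\psi(s\bmod\fq)
\]
has at least $q^{-\eps}\min\{n^{1/2},n^2/q\}$ distinct eigenvalues.
\end{theorem}

The case $K=\Q(i)$ covers the Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS88}. For random generators no prime has to be excluded, and characters of smaller order are allowed.

\begin{theorem}\label{thm:random}
Fix $r\geq1$. Let $q\geq5$ be any prime, and let $s_1,\dots,s_r$ be independent and uniform in $\PGL_2(\F_q)$. With probability $1-O(q^{-\eps/2})$, for every $\psi$ of order $n\geq3$ the operator $\sum_i(\rho_\psi(s_i)+\rho_\psi(s_i^{-1}))$ has at least $q^{-\eps}\min\{q^{1/2},n\}$ distinct eigenvalues.
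\end{theorem}

\begin{remark}
For $S=\{\diag(2,1)^{\pm1}\}$ every block has at most $\ord_q(2)$ distinct eigenvalues. So Theorem \ref{thm:cayley} contains the classical fact that $\ord_q(2)\geq q^{1/2-o(1)}$ for almost all $q$. It also follows that the exceptional set in Theorem \ref{thm:cayley} cannot always be finite if there are infinitely many Mersenne primes.
\end{remark}

\subsection{Sketch of the proofs}

We describe the proof of Theorem \ref{thm:hecke} when $w=2$ and $\chi$ has order $(q-1)/2$. It has two independent parts.

\subsubsection{From the level to the weight}
We first recall the argument for the order of $2$, as in \cite{Hoo67,EM99}. A prime $q$ with $\ord_q(2)\leq D$ divides the nonzero integer $\prod_{j\leq D}(2^j-1)$, whose logarithm is $O(D^2)$. So there are $O(D^2)$ such primes. It is essential that this integer does not depend on $q$.

The space $S_2(q,\chi)$ does depend on $q$. However, $\nu(q,\chi)$ does not change when $\chi$ is replaced by a Galois conjugate. We may therefore assume that $\chi=\omega^{k-2}$, where $\omega$ is the Teichm\"uller character and $k$ is slightly smaller than $q^{1/2}$. Modulo $q$, the spectrum of $T_p$ on $S_2(q,\omega^{k-2})$ then contains its spectrum on $S_k(\SL_2(\Z))$, up to two Eisenstein eigenvalues. The latter space is independent of $q$.

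Suppose that $T_p$ has at least $2D$ distinct eigenvalues on $S_k(\SL_2(\Z))$, with $D\asymp k$. Then
\[
\det\big(\tr T_p^{i+j}\big)_{0\leq i,j<2D}
\]
is a nonzero integer with logarithm $O(k^3)$. If fewer than $D$ eigenvalues remain distinct modulo $q$, this integer is divisible by $q^D$. That can happen for only $O(k^2)$ primes. Centeleghe \cite{Cen11} used valuations of discriminants in a similar way to count eigensystems modulo $q$ numerically.

\subsubsection{Multiplicities in the weight aspect}
It remains to find $\gg k$ distinct eigenvalues in weight $k$. The operator $T_p$ acts on period polynomials through a finite sum of M\"obius substitutions that does not depend on $k$. For an auxiliary prime $\ell$, a substitution that is $\ell$-adically close to the identity is a differential operator of infinite order with rapidly decreasing coefficients. Such an operator behaves like one of finite order, so its kernel has bounded dimension.

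This method is due to Fu \cite{Fu24}, building on Ardakov and Wadsley \cite{AW13}, who used it for a fixed Iwasawa module. We need a bound that is uniform in the eigenvalue. We obtain it from a Noetherian argument of the kind used by Denef and van den Dries \cite{DvdD88}, and we give a self-contained proof in \S\ref{s:weight}.

\section{Preliminaries}

Implied constants may depend on $p,w,K,S,r$ and $\eps$. For an endomorphism $B$ of a finite-dimensional vector space, let $\mu(B)$ be the degree of its minimal polynomial. This is the dimension of the span of the powers of $B$. It is unchanged by extension of scalars, and it equals the number of distinct eigenvalues if $B$ is diagonalizable.

For a field $F$ and an even integer $k\geq0$, let $V_k(F)$ be the space of polynomials in $F[x]$ of degree at most $k$. The group $\PGL_2(F)$ acts on it on the left by
\begin{equation}\label{e:action}
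(gf)(x)=\frac{(bx+d)^k}{(ad-bc)^{k/2}}\,f\Big(\frac{ax+c}{bx+d}\Big),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation}
For each prime $q$ we fix an isomorphism $\C\cong\overline{\Q}_q$. Congruences modulo $q$ are taken modulo the maximal ideal of $\overline\Z_q$. We write $\omega:\overline\F_q^\times\to\C^\times$ for the Teichm\"uller lift, and also for the Dirichlet character that it defines.

\begin{lemma}\label{lem:corank}
Let $M$ be a square matrix over a commutative local ring with maximal ideal $\mathfrak m$. If $M\bmod\mathfrak m$ has corank at least $D$, then $\det M\in\mathfrak m^D$.
\end{lemma}

\begin{proof}
After multiplying $M$ on the left by an invertible matrix, $D$ of its rows have all their entries in $\mathfrak m$.
\end{proof}

\subsection{Representations of \texorpdfstring{$\PGL_2(\F_q)$}{PGL2(Fq)}}\label{ss:reps}

Let $q\geq5$. For $\eta=\pm1$ let $Z_\eta$ be a maximal torus of $\PGL_2(\F_q)$ of order $q+\eta$. It is cyclic, and every element of order prime to $q$ is conjugate into $Z_1$ or $Z_{-1}$. Applying $\omega$ to the ratio of the two eigenvalues gives a generator $\omega_\eta$ of the character group of $Z_\eta$.

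A character $\psi$ of $Z_\eta$ of order at least $3$ determines an irreducible representation $\rho_\psi$ of dimension $q-\eta$. Its character equals $-\eta(\psi+\bar\psi)$ on $Z_\eta\setminus\{1\}$, vanishes on $Z_{-\eta}\setminus\{1\}$, and equals $-\eta$ on the nontrivial unipotent elements. The reduction of $\rho_\psi$ modulo $q$ is well known (see \cite[Lemma 3.1.1]{CDT99}), and we recall the computation in the next proof.

\begin{lemma}\label{lem:reps}
Let $A\in\Z[\PGL_2(\F_q)]$ be invariant under $g\mapsto g^{-1}$, and let $\psi$ be a character of $Z_\eta$ of order $n\geq3$. Suppose that $1\leq m<q/4$ and that $m$ has order $n$ in the additive group $\Z/(q+\eta)\Z$. Put $k=2m-1-\eta$. Then $\rho_\psi(A)$ has at least $\mu(A|V_k(\F_q))$ distinct eigenvalues.
\end{lemma}

\begin{proof}
The characters $\psi$ and $\omega_\eta^m$ have the same order, so an automorphism of $\C$ takes one to the other. Since $A$ has rational coefficients, we may assume that $\psi=\omega_\eta^m$.

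Let $\tau=\det^{(q-1)/2}$. We claim that the composition factors of $\rho_\psi$ modulo $q$ are those of $V_k\oplus(\tau\otimes V_{q-1-2m})$. On $Z_{\eta'}$, for either sign $\eta'$, the Brauer character of this sum is
\[
\sum_{|i|\leq k/2}\omega_{\eta'}^{i}+\sum_{|i|\leq (q-1)/2-m}\omega_{\eta'}^{i+(q+\eta')/2}.
\]
If $\eta'=-\eta$, each residue modulo $q+\eta'$ occurs once as an exponent. If $\eta'=\eta$, the same is true except that each of $\pm m$ occurs $1-\eta$ times. This agrees with the character of $\rho_\psi$ and proves the claim. Since $k<q$, the module $V_k(\overline\F_q)$ is irreducible, so it is a subquotient of the reduction of a lattice in $\rho_\psi$.

The operator $\rho_\psi(A)$ is Hermitian, so the degree of its minimal polynomial is the number of its distinct eigenvalues. This polynomial is monic with integral coefficients, and its reduction annihilates $A$ on $V_k(\overline\F_q)$.
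\end{proof}

\subsection{Modular forms of level one}\label{ss:forms}

Let $S_k$ be the space of cusp forms of even weight $k$ for $\SL_2(\Z)$, so that $\dim S_k=k/12+O(1)$. Let $\Phi_k\in\Z[y]$ be the characteristic polynomial of $T_p$ on $S_k$. Its roots are real and have absolute value at most $2p^{k/2}$. We use three further facts.
\begin{enumerate}
\item[(M1)] \cite{Man73,CZ93} The period map $f\mapsto\int_0^{i\infty}f(z)(z-x)^{k-2}\,dz$ embeds $S_k$ in $V_{k-2}(\C)$. There is an element $A\in\Q[\PGL_2(\Q)]$, depending only on $p$, such that this embedding intertwines $T_p$ with $p^{k/2-1}A$.
\item[(M2)] \cite{Ser97,CDF97} As $k\to\infty$, the roots of $\Phi_k$, divided by $p^{(k-1)/2}$, equidistribute with respect to a measure without atoms. In particular the largest multiplicity of a root is $o(k)$.
\item[(M3)] \cite[Theorem 3.5]{AS86}, \cite[Proposition 9.3]{Gro90} If $q\geq5$ and $4\leq k\leq q-1$, then for every eigenform in $S_k$ there is an eigenform in the space $M_2(q,\omega^{k-2})$ of modular forms whose eigenvalues at the primes different from $q$ are the same modulo $q$.
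\end{enumerate}

\begin{lemma}\label{lem:forms}
Let $q\geq5$ and $q\neq p$. Let $\chi$ be a character modulo $q$ of order $n$ with $\chi(-1)=(-1)^w$. Suppose that $m$ has order $n$ in $\Z/(q-1)\Z$, and that $k=m+w$ satisfies $4\leq k\leq q-1$. Then $k$ is even. If $\Phi_k$ has at least $D$ distinct roots in $\overline\F_q$, then $\nu(q,\chi)\geq D-2$.
\end{lemma}

\begin{proof}
An automorphism $\sigma$ of $\C$, applied to Fourier coefficients, maps $S_w(q,\chi)$ to $S_w(q,\chi^\sigma)$ and commutes with $T_p$. So we may assume that $\chi=\omega^m$. Then $(-1)^m=(-1)^w$, and $k$ is even.

The generalized Bernoulli number $B_{1,\omega^{-1}}=q^{-1}\sum_{a=1}^{q-1}a\,\omega^{-1}(a)$ has $q$-adic valuation $-1$. Hence the Eisenstein series
\[
E=1-\frac{2}{B_{1,\omega^{-1}}}\sum_{j\geq1}\sum_{d\mid j}\omega^{-1}(d)\,e^{2\pi ijz}\in M_1(q,\omega^{-1})
\]
is congruent to $1$ modulo $q$. Let $a$ be a root of $\Phi_k$. Let $g$ be the corresponding form from (M3), scaled to be integral with nonzero reduction. Then $gE^{w-2}$ lies in $M_w(q,\chi)$. Modulo $q$ it is an eigenvector of $T_p$ with eigenvalue $a$, because $\chi(p)p^{w-1}\equiv\omega^{k-2}(p)p$. So some eigenvalue of $T_p$ on $M_w(q,\chi)$ is congruent to $a$. The lemma follows, since $S_w(q,\chi)$ has codimension at most $2$ in $M_w(q,\chi)$.
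\end{proof}

\section{Bounding eigenspaces in the weight aspect}\label{s:weight}

\subsection{Differential operators of infinite order}

Let $\ell$ be an odd prime, and let $\C_\ell$ be the completion of $\overline\Q_\ell$. Angle brackets denote rings of power series whose coefficients tend to zero, and $\|\cdot\|$ is the largest absolute value of a coefficient. Put
\[
R=\Z_\ell\langle x,\kappa\rangle,\qquad \nabla=\ell\,\frac{\partial}{\partial x},\qquad
\cD=\Big\{\sum_{j\geq0}b_j\nabla^j:\ b_j\in R,\ \|b_j\|\to0\Big\}.
\]
Multiplication in $\cD$ is given by Leibniz's rule. The ring $\cD$ is $\ell$-adically complete and has no $\ell$-torsion, and $\cD/\ell\cD$ is the commutative polynomial ring $\F_\ell[x,\kappa,\nabla]$. So its associated graded ring is Noetherian, and therefore $\cD$ is left Noetherian. For the same reason $R$ is Noetherian.

For $\delta\in\cD$ and an even integer $k$, let $\delta^{(k)}$ be the series obtained by setting $\kappa=k/2$. The map $\delta\mapsto\delta^{(k)}$ makes $\C_\ell\langle x\rangle$ a left $\cD$-module.

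Suppose that $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\Z_\ell)$ is congruent to the identity modulo $\ell^2$. Then
\[
\frac{(bx+d)^2}{ad-bc}=1+\ell^2u(x),\qquad \frac{ax+c}{bx+d}=x+\ell^2v(x)
\]
with $u,v\in\Z_\ell\langle x\rangle$. The numbers $\ell^j/j!$ lie in $\Z_\ell$ and tend to zero, so
\[
\widehat h=\sum_{i\geq0}\binom{\kappa}{i}(\ell^2u)^i\cdot\sum_{j\geq0}\frac{(\ell v)^j}{j!}\nabla^j
\]
belongs to $\cD$. By \eqref{e:action} and Taylor's formula,
\begin{equation}\label{e:taylor}
hf=\widehat h^{(k)}f\qquad\text{for all even $k\geq0$ and all } f\in V_k(\C_\ell).
\end{equation}

\begin{lemma}\label{lem:kernel}
Given $\delta_0,\dots,\delta_d\in\cD$, there is an integer $N$ with the following property. Let $k$ be even, and let $\theta$ be a $\C_\ell$-linear combination of $\delta_0^{(k)},\dots,\delta_d^{(k)}$ that is not the zero series. Then the polynomials $f\in\C_\ell[x]$ with $\theta f=0$ form a space of dimension at most $N$.
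\end{lemma}

\begin{proof}
Write $\delta_t=\sum_jb_{t,j}\nabla^j$, and let $\cM\subset R^{d+1}$ be the $R$-module generated by the vectors $\mathbf b_j=(b_{0,j},\dots,b_{d,j})$. By the Artin--Rees lemma, $\cM\cap\ell^cR^{d+1}\subset\ell\cM$ for some $c$. Since $\mathbf b_j\to0$, we can choose $N$ such that $\mathbf b_0,\dots,\mathbf b_N$ generate $\cM$ and $\mathbf b_j\in\ell\cM$ for all $j>N$.

Now write $\theta=\sum_j\beta_j\nabla^j$ with $\beta_j\in\C_\ell\langle x\rangle$. Specializing the relations $\mathbf b_j\in\ell\sum_{i\leq N}R\,\mathbf b_i$ gives
\[
\|\beta_j\|\leq|\ell|\max_{i\leq N}\|\beta_i\|\qquad(j>N).
\]
Scale $\theta$ so that $\max_j\|\beta_j\|=1$, and let $n$ be the largest index with $\|\beta_n\|=1$. Then $n\leq N$. The residue field of $\C_\ell$ is infinite, so there is a point $x_0$ with $|x_0|\leq1$ and $|\beta_n(x_0)|=1$.

Let $f\neq0$ be a polynomial with $\theta f=0$, and put $y_i=(\nabla^if)(x_0)$. Let $t$ be the least index at which $|y_t|$ is maximal. We claim that $t<n$. Otherwise, apply $\nabla^{t-n}$ to the equation $\theta f=0$ and evaluate at $x_0$. This gives the finite sum
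\[
\sum_{j\geq0}\sum_{i=0}^{t-n}\binom{t-n}{i}(\nabla^i\beta_j)(x_0)\,y_{j+t-n-i}=0.
\]
The term with $i=0$ and $j=n$ has absolute value $|y_t|$. Every other term is strictly smaller. For $i\geq1$ this holds because $\|\nabla^i\beta_j\|\leq|\ell|$. For $i=0$ and $j>n$ it holds because $\|\beta_j\|<1$. For $i=0$ and $j<n$ it holds by the minimality of $t$. This contradiction proves the claim.

Hence $f\mapsto(y_0,\dots,y_{n-1})$ is injective on the polynomial solutions.
\end{proof}

\subsection{Eigenspaces of an element of the group ring}

We regard the number field $K$ as a subfield of $\C$.

\begin{proposition}\label{prop:eigenspaces}
Let $A\in\Q[\PGL_2(K)]$. There is a constant $C$, depending on $A$, such that the following holds for all sufficiently large even $k$. There is a nonzero polynomial $P_k\in\C[y]$ of degree at most $C$ such that every eigenspace of $A$ on $P_k(A)V_k(\C)$ has dimension at most $C$.
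\end{proposition}

\begin{proof}
We may assume that $A$ has integer coefficients. Choose an odd prime $\ell$ and an embedding $K\to\Q_\ell$ under which the support of $A$ lies in $G=\PGL_2(\Z_\ell)$. Extend the embedding to an isomorphism $\C\cong\C_\ell$.

Let $H$ be the kernel of the reduction map $G\to\PGL_2(\Z/\ell^2\Z)$, and let $g_1=1,g_2,\dots,g_d$ represent $H\backslash G$. For $f\in V_k(\C_\ell)$ let $\iota(f)$ be the column vector with entries $g_1f,\dots,g_df$. Each $g_iA$ is an integer combination of elements $hg_j$ with $h\in H$. By \eqref{e:taylor} there is therefore a $d\times d$ matrix $\widehat A$ over $\cD$, independent of $k$, such that
\[
\iota(Af)=\widehat A^{(k)}\iota(f).
\]

Consider the first rows of the matrices $1,\widehat A,\dots,\widehat A^{\,d}$. These $d+1$ elements of the left module $\cD^d$ are linearly dependent. Indeed, iterating an injection $\cD^{d}\oplus\cD\to\cD^d$ would produce an infinite direct sum inside the Noetherian module $\cD^d$. So there are $\delta_0,\dots,\delta_d\in\cD$, not all zero, such that
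\begin{equation}\label{e:relation}
\sum_{t=0}^d\delta_t^{(k)}(A^tf)=0\qquad\text{for all even $k\geq0$ and all } f\in V_k(\C_\ell).
\end{equation}
By Strassmann's theorem, a nonzero element of $\Z_\ell\langle\kappa\rangle$ has only finitely many zeros in $\Z_\ell$. Hence, for large $k$, the series $\delta_t^{(k)}$ span a nonzero vector space $W_k$ over $\C_\ell$.

We view $\sum_t\delta_t^{(k)}y^t$ as a polynomial in $y$ with values in $W_k$. Let $P_k$ be the greatest common divisor of its coordinates in a basis of $W_k$. Then $\deg P_k\leq d$ and
\[
\sum_t\delta_t^{(k)}y^t=P_k(y)\,\theta(y),\qquad \theta(y)=\sum_t\theta_ty^t,\quad\theta_t\in W_k,
\]
where $\theta(a)\neq0$ for every $a\in\C_\ell$. By \eqref{e:relation}, every $f\in P_k(A)V_k(\C_\ell)$ satisfies $\sum_t\theta_t(A^tf)=0$. If also $Af=af$, then $\theta(a)f=0$. By Lemma \ref{lem:kernel}, such $f$ form a space of dimension at most $N$. We take $C=\max\{d,N\}$.
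\end{proof}

\begin{proposition}\label{prop:weight}
There is a constant $c\in(0,1]$ such that the following hold for all sufficiently large even $k$.
\begin{enumerate}
\item The polynomial $\Phi_k$ has at least $2ck$ distinct roots.
\item For $S$ as in Theorem \ref{thm:cayley} and $A=\sum_{s\in S}s$, we have $\mu(A|V_k(K))\geq2ck$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Proposition \ref{prop:eigenspaces} to the element $A$ of (M1), acting on $V_{k-2}(\C)$. An eigenvector whose eigenvalue is not a root of $P_{k-2}$ lies in the image of $P_{k-2}(A)$. Since $T_p$ is diagonalizable, every root of $\Phi_k$ has multiplicity at most $C$, with at most $C$ exceptions. By (M2) the exceptions have total multiplicity $o(k)$. This proves (1).

For (2), we first bound the rank of $P_k(A)$ from below. Since $S$ generates an infinite group, some element has word length exactly $\deg P_k$. It has a positive coefficient in $A^{\deg P_k}$ and does not occur in lower powers of $A$. So $P_k(A)$ is a nonzero element of the group ring. Its support $F$ has size at most $L=(|S|+1)^C$.

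Let $u=\lfloor(k+1)/L\rfloor$. For $g\in F$ write $x^g=(ax+c)/(bx+d)$ as in \eqref{e:action}. Distinct M\"obius transformations agree at no more than two points. So we can choose $x_1,\dots,x_u\in\C$ such that the points $x_i^g$, for $i\leq u$ and $g\in F$, are finite and pairwise distinct. There are at most $k+1$ of them, so the values of $f\in V_k(\C)$ at these points can be prescribed arbitrarily. By \eqref{e:action}, so can the values of $P_k(A)f$ at $x_1,\dots,x_u$. Hence $\dim P_k(A)V_k(\C)\geq u$.

On this subspace $A$ has at most $C$ Jordan blocks for each eigenvalue. So its minimal polynomial has degree at least $u/C$.
\end{proof}

\section{Distinct eigenvalues in the level aspect}

\subsection{Counting exceptional primes}

Let $c$ be as in Proposition \ref{prop:weight}, let $k$ be large and even, and let $D$ be an integer with $1\leq D\leq ck$. We define $\cB_1(k,D)$ to be the set of primes $q$ for which $\Phi_k$ has fewer than $D$ distinct roots in $\overline\F_q$.

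In the setting of Theorem \ref{thm:cayley}, lift the elements of $S$ to matrices over the ring of integers $\mathcal O_K$. Fix a positive integer $M$ divisible by all their determinants, and put $A=\sum_{s\in S}s$. We define $\cB_2(k,D)$ to be the set of primes $q\nmid M$ such that $\mu(A|V_k(\mathcal O_K/\fq))<D$ for some prime $\fq$ above $q$. For odd $k$ we let both sets be empty.

\begin{lemma}\label{lem:bad}
We have $\#\cB_i(k,D)\ll kD$ for $i=1,2$.
\end{lemma}

\begin{proof}
In each case we find a nonzero integer $\Delta$ with $\log|\Delta|\ll kD^2$ that is divisible by $q^D$ for every $q\in\cB_i(k,D)$. This proves the lemma.

For $i=1$, let $\Delta$ be the determinant of the integer matrix
\[
\big(\tr(T_p^{j+j'}|S_k)\big)_{0\leq j,j'<2D}=\sum_{a}\mathbf v_a^{\top}\mathbf v_a,\qquad \mathbf v_a=(1,a,\dots,a^{2D-1}).
\]
Here $a$ runs over the roots of $\Phi_k$ with multiplicity. The roots are real, and at least $2D$ of them are distinct. So the matrix is positive definite and $\Delta\neq0$. Its entries are at most $k(2p^{k/2})^{4D}$ in absolute value, which gives $\log\Delta\ll kD^2$. If $q\in\cB_1(k,D)$, the vectors $\mathbf v_a$ take fewer than $D$ values modulo $q$. The matrix then has rank less than $D$ modulo $q$, and Lemma \ref{lem:corank} gives $q^D\mid\Delta$.

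For $i=2$, let $B$ be the matrix of $M^{k/2}A$ in the monomial basis of $V_k(K)$. Its entries lie in $\mathcal O_K$, and its operator norm is $e^{O(k)}$ under every embedding $K\to\C$. Form the $2D\times(k+1)^2$ matrix whose rows list the entries of
\begin{equation}\label{e:powers}
1,\ B,\ \dots,\ B^{2D-1}.
\end{equation}
By Proposition \ref{prop:weight} these rows are independent, so the matrix has a nonzero minor $\Delta_0$ of size $2D$. Let $\Delta=N_{K/\Q}(\Delta_0)$. The entries have size $e^{O(kD)}$ under every embedding, so $\log|\Delta|\ll kD^2$. If $q\in\cB_2(k,D)$, the matrix has rank less than $D$ modulo some $\fq$ above $q$. By Lemma \ref{lem:corank} we have $\fq^D\mid\Delta_0$, and hence $q^D\mid\Delta$.
\end{proof}

The weight $k$ has to be adapted to the order of the character. The next lemma shows that a short list of weights serves all primes and all orders. Put
\[
Y(q,n)=q^{-\eps}\min\{n^{1/2},n^2/q\}.
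\]

\begin{lemma}\label{lem:select}
Fix $i\in\{1,2\}$, a sign $\eta$, and integers $a\geq1$ and $b$. All but $O(X^{1-\eps/2})$ primes $q\leq X$ have the following property. For every divisor $n$ of $q+\eta$ with $Y(q,n)>1$, there are integers $m$ and $D$ such that, with $k=am+b$,
\begin{itemize}
\item $\log q\leq m<q/4$, and $m$ has order $n$ in $\Z/(q+\eta)\Z$;
\item $Y(q,n)+2\leq D\leq ck$;
\item $q\notin\cB_i(k,D)$.
\end{itemize}
\end{lemma}

\begin{proof}
By dyadic summation, it suffices to treat $X<q\leq2X$ with $X$ large. If $q+\eta=en$, then $n\leq3X/e$, so
\[
Y(q,n)\leq Y_e:=9X^{-\eps}\min\{(X/e)^{1/2},\,X/e^2\}.
\]
We need only consider those $e$ with $Y_e>1$, and these satisfy $e\leq3X^{1/2}$. For each of them put
\[
D_e=\lceil Y_e\rceil+2,\qquad J_e=\max\Big\{\frac{2D_e}{ce},\,(\log X)^2\Big\}.
\]
By Chebyshev's estimate we can fix a set $\mathcal J_e$ of $\lceil2\log X\rceil$ primes in $[J_e,2J_e]$. For $j\in\mathcal J_e$ put $k_{e,j}=aej+b$. Then $k_{e,j}\geq ej/2\geq D_e/c$ and $k_{e,j}\ll D_e+e(\log X)^2$. None of these choices depends on $q$.

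We discard the primes that lie in one of the sets $\cB_i(k_{e,j},D_e)$. Both $D_e^2$ and $eD_e$ are $O(X^{1-\eps}/e)$. So by Lemma \ref{lem:bad} the number of discarded primes is
\[
\ll\log X\sum_{e}\big(D_e^2+eD_e(\log X)^2\big)\ll X^{1-\eps}(\log X)^4\ll X^{1-\eps/2}.
\]

Now let $q$ be one of the remaining primes, and let $q+\eta=en$ with $Y(q,n)>1$. The integer $n$ has fewer than $2\log X$ prime factors, so some $j\in\mathcal J_e$ does not divide it. Then $m=ej$ has order $n$ in $\Z/en\Z$, and $(\log X)^2\leq m\ll X^{1/2}(\log X)^2$. This $m$ and $D=D_e$ have the required properties.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Let $q$ be a large prime that has the property in Lemma \ref{lem:select} for $i=1$, $\eta=-1$, $a=1$ and $b=w$. Let $\chi$ have order $n$. If $Y(q,n)\leq1$ there is nothing to prove, because $S_w(q,\chi)\neq0$. Otherwise take $m$, $D$ and $k=m+w$ from that lemma. Then $4\leq k\leq q-1$, and $k$ is even by Lemma \ref{lem:forms}. Since $q\notin\cB_1(k,D)$, the polynomial $\Phi_k$ has at least $D$ distinct roots in $\overline\F_q$. Lemma \ref{lem:forms} now gives
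\[
\nu(q,\chi)\geq D-2\geq Y(q,n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cayley}]
Let $q\nmid M$ be a large prime that has the property in Lemma \ref{lem:select} for $i=2$, $a=2$, $b=-1-\eta$ and both signs $\eta$. Let $\psi$ be a character of $Z_\eta$ of order $n\geq3$. We may assume that $Y(q,n)>1$. Take $m$, $D$ and $k=2m-1-\eta$ from that lemma. By Lemma \ref{lem:reps}, and since $q\notin\cB_2(k,D)$, the number of distinct eigenvalues is at least
\[
\mu(A|V_k(\mathcal O_K/\fq))\geq D\geq Y(q,n).\qedhere
\]
\end{proof}

For random generators, the degree of a polynomial takes the place of the size of an integer. We use the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}: if $\Delta$ is a nonzero polynomial in $v$ variables over $\F_q$, then its orders of vanishing at the points of $\F_q^v$ add up to at most $q^{v-1}\deg\Delta$.

\begin{proof}[Proof of Theorem \ref{thm:random}]
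We may assume that $q$ is large. Lift the $s_i$ to independent uniform elements of $\GL_2(\F_q)$, and put $A=\sum_i(s_i+s_i^{-1})$. We first show that, for even $k$ and $1\leq D\leq k/4$,
\begin{equation}\label{e:prob}
\mathbb P\big(\mu(A|V_k(\F_q))<D\big)\ll kD/q.
\end{equation}

Represent $s_i^{-1}$ by the adjugate of $s_i$, and let $B$ be the matrix of $(\prod_i\det s_i)^{k/2}A$ on $V_k$. Its entries are polynomials of degree at most $rk$ in the $4r$ entries of $s_1,\dots,s_r$. Consider the point where $s_1=\diag(z,1)$ and the other $s_i$ are the identity, with $z\in\overline\F_q^\times$ of order greater than $k$. There $A$ has the $k/2+1$ distinct eigenvalues $z^t+z^{-t}+2r-2$, for $0\leq t\leq k/2$. So the matrix with rows \eqref{e:powers} has a minor $\Delta$ of size $2D$ that is a nonzero polynomial, and $\deg\Delta\leq2rkD^2$.

Apply Lemma \ref{lem:corank} in the local ring of a point of $\GL_2(\F_q)^r$ at which $\mu(A|V_k(\F_q))<D$. It shows that $\Delta$ vanishes there to order at least $D$. So there are at most $2rkD\,q^{4r-1}$ such points. Since $\#\GL_2(\F_q)\geq q^4/2$, this proves \eqref{e:prob}.

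Now fix a sign $\eta$ and a factorization $q+\eta=en$ with $n\geq3$. Put $Y=q^{-\eps}\min\{q^{1/2},n\}$. We may assume that $Y>1$, so that $e\leq2q^{1-\eps}$. Let $D=\lceil Y\rceil$ and $J=\max\{3D/e,(\log q)^2\}$. Choose a prime $j\in[J,2J]$ that does not divide $n$, and put $m=ej$ and $k=2m-1-\eta$. Then $m$ has order $n$ in $\Z/(q+\eta)\Z$, and
\[
4D\leq k\ll D+e(\log q)^2,\qquad m<q/4.
\]
By Lemma \ref{lem:reps} and \eqref{e:prob}, every character of $Z_\eta$ of order $n$ gives at least $D$ distinct eigenvalues, except on an event of probability
\[
\ll\frac{D^2+eD(\log q)^2}{q}\ll q^{-\eps}(\log q)^2.
\]
Summing over both signs and over the $q^{o(1)}$ divisors $n$ of $q+\eta$ completes the proof.
\end{proof}

\end{document}
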